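# Purely absolutely continuous spectrum and ballistic transport in quasi-periodic media of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the acoustic operator −∇·a∇ on ℝ^d with Gevrey quasi-periodic coefficients of arbitrary contrast. For almost every frequency matrix and every phase, we prove that its lower spectrum is purely absolutely continuous and that every low-energy wave moves ballistically for all time. We prove the same for quasi-periodic Schrödinger operators on ℝ^d at high energy, and on ℝ^d and ℤ^d on the whole spectrum at small coupling.

## 1. Introduction

Let $b,d\ge1$ and $\mathbb T^b=(\mathbb R/2\pi\mathbb Z)^b$. A function on $\mathbb T^b$ is *Gevrey* if its Fourier coefficients are $O(e^{-|n|^\sigma})$ for some $\sigma>0$. Fix a real Gevrey function $V$ and a Gevrey field $a$ of real symmetric positive definite $d\times d$ matrices. Neither is assumed small or close to a constant. For a frequency matrix $\Omega\in\mathbb R^{b\times d}$, a phase $\theta\in\mathbb T^b$ and $\lambda\in[-1,1]$, consider

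- **(A)** $H=-\nabla\cdot a(\theta+\Omega x)\nabla$ on $L^2(\mathbb R^d)$;
- **(S)** $H=-\Delta+\lambda V(\theta+\Omega x)$ on $L^2(\mathbb R^d)$;
- **(Z)** $H=-\Delta+\lambda V(\theta+\Omega x)$ on $\ell^2(\mathbb Z^d)$.

### Previous results

For (A) with smooth coefficients and Diophantine frequencies, Benoit and Gloria [BG] proved ballistic transport at wave number $\varepsilon$ up to times $\varepsilon^{-\gamma}$, for every $\gamma$. They suggested that it could hold for all times. For Gevrey coefficients, [DGR] and [DG] reach stretched exponential times. Duerinckx and Gloria [DG] deduce that any eigenfunction of low energy must be very spread out, and they state the continuity of the lower spectrum as an open problem.

For $d=1$, Eliasson [E] proved that (S) is purely absolutely continuous at high energy or small coupling, for analytic $V$ and Diophantine frequencies. See [GK] for one-dimensional ballistic transport.

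For $d\ge2$, Bourgain [B2] constructed some absolutely continuous spectrum for a model on $\mathbb Z^2$. Following the two-dimensional works [KS, KLSS], Karpeshina, Parnovski and Shterenberg treated (S) with a trigonometric polynomial $V$ and almost every $\Omega$. They proved that the absolutely continuous spectrum contains a half-line [KPS1], and obtained a time-averaged ballistic lower bound for a class of initial data [KPS2]. These results do not exclude singular spectrum at the same energies. Shi [Sh] excluded eigenvalues for (S) at small coupling, in a bounded energy range, for most block-diagonal $\Omega$, and conjectured pure absolute continuity.

To my knowledge, pure absolute continuity was not known for any of these models when $d\ge2$, outside cases that reduce to periodic or one-dimensional operators.

### New results

**Theorem 1.** For almost every $\Omega$ there are $E_-,E_+,\lambda_0>0$ such that, for every $\theta$, the spectrum of $H$ in $I$ is purely absolutely continuous in each of the following cases:

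1. model (A), with $I=(0,E_-)$;
2. model (S), with $|\lambda|\le1$ and $I=(E_+,\infty)$;
3. models (S) and (Z), with $|\lambda|\le\lambda_0$ and $I=\mathbb R$.

In (A), $0$ is the bottom of the spectrum and is not an eigenvalue, so case 1 covers $[0,E_-)$. Write $\mathcal H_I=\operatorname{Ran}1_I(H)$.

**Theorem 2.** In the same cases, let $\Phi\in C^\infty(I)$ be real with $\Phi'>0$. There are commuting self-adjoint operators $Q=(Q_1,\dots,Q_d)$ on $\mathcal H_I$, commuting with $H$, such that $\bigcap_i\ker Q_i=\{0\}$ and
$$\lim_{t\to+\infty}\big\|F(x/t)e^{-it\Phi(H)}f-e^{-it\Phi(H)}F(Q)f\big\|=0\tag{1.1}$$
for every $f\in\mathcal H_I$ and every bounded continuous $F$ on $\mathbb R^d$.

The choices $\Phi(E)=E$ and $\Phi(E)=\sqrt E$ give the Schrödinger and wave groups. Thus, for every normalized state in $\mathcal H_I$, the law of $x/t$ converges to a probability measure with no atom at $0$. No time average is taken.

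**Corollary 3.** In case 1, if $u_0\in L^2$ and $1_I(H)u_0\ne0$, then
$$\liminf_{t\to\infty}\ t^{-1}\big\|\,|x|\cos(t\sqrt H)u_0\big\|_{L^2}>0.$$

The hypothesis holds whenever $\int\nabla\bar u_0\cdot a\nabla u_0<E_-\|u_0\|^2$, in particular for all sufficiently wide Gaussians. This is the all-time transport anticipated in [BG], with a constant depending on the datum.

The full-measure set of frequencies depends on $a$ or $V$. We do not treat every Diophantine frequency, merely $C^\infty$ coefficients, or random media.

### Method

Sections 2–4 give a multiscale analysis of the Aubry dual operator. They use Cartan's estimate as in [BGS] and Bourgain's elimination of frequencies [B3, JLS]. The initial step at high energy uses Bourgain's chain argument [B1], together with the strong Diophantine condition and radial monotonicity of [KPS1]. We prove the versions we need.

The main new argument is in Sections 5–7, and it does not construct Bloch waves. Up to time $t$, the dual dynamics is approximated by that of a matrix of size $(\log t)^C$. The eigenprojections and group velocities of this matrix are semi-algebraic in the momentum. Their total variation is therefore at most $(\log t)^C$, however small the gaps between eigenvalues are. It follows that matrix elements of the averaged velocity converge at the rate $(\log t)^C/t$. This rate is square integrable, which gives absolute continuity.

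### Conventions

We write $|\cdot|$ for the sup norm, $|\cdot|_2$ for the Euclidean norm, and $\Lambda_r=\{n\in\mathbb Z^b:|n|\le r\}$. A *cube* is a closed ball for the sup norm. A subscript $\Lambda$ on a matrix denotes restriction to $\Lambda\times\Lambda$.

Set $\omega_n=\Omega^{T}n\in\mathbb R^d$. It suffices to consider $\Omega$ in a fixed cube $\mathcal O$ of volume one. Rescaling $a$ and decreasing $\sigma$, we assume
$$a\ge\mathrm{Id},\qquad |\hat a(n)|+|\hat V(n)|\le Ce^{-3|n|^\sigma},\qquad 0<\sigma<1 .$$
In Sections 2–4, exponents depend only on $b,d,\sigma$ (and on $\beta$ in Lemma 4). Multiplicative constants may also depend on $a,V,\mathcal O$. From Section 3 on, the meaning of "large" may depend on $\Omega$. In Sections 2–4 none of these depends on $E$, $\lambda$ or $k$.

## 2. Semi-algebraic sets and elimination of frequencies

A set has *complexity at most $D$*, where $D\ge2$, if it is a Boolean combination of sign conditions on nonzero real polynomials whose degrees sum to at most $D$. The complexity of a function is that of its graph. The number of variables will always be bounded in terms of $b,d$. A set is *$h$-thin* if it contains no cube of radius $h$. We use three standard facts.

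**(F1)** A set defined from sets of complexity at most $D$ by a fixed first-order formula has complexity at most $D^C$. This is effective quantifier elimination [BPR, Ch. 14].

**(F2)** If $X$ is $h$-thin and has complexity at most $D$, its closed $h$-neighbourhood fills at most a proportion $CDh/R$ of any cube of radius $R$.

Indeed, $X$ lies within $h$ of the zero set of the product of its defining polynomials, so this is Wongkew's tube estimate [W]. In particular, the neighbourhood is $2CDh$-thin.

**(F3)** Let $u$ have complexity at most $D$, satisfy $|u|\le1$, and be extended by zero outside its domain. Its variation on each line parallel to an axis is at most $D^C$. Hence, for each cube $B$,
$$\int_B|\nabla u|\le C_BD^C,\qquad \int_B|u(k+y)-u(k)|\,dk\le C_BD^C|y|.$$

Here $\nabla u$ is the pointwise gradient, which exists almost everywhere. To see (F3), consider the points of a line near which $u$ is neither constant nor continuous and strictly monotone. They form a finite set by the semi-algebraic monotonicity theorem, and there are at most $D^C$ of them by (F1).

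The following is a version of Bourgain's lemma [B3].

**Lemma 4.** Given $\beta\ge2$, there is $C_*=C_*(b,d,\beta)$ such that the following holds for large $D$. Let $S\subset\mathcal O\times\mathbb R^2\times[-D,D]^d$ have complexity at most $D$. There is a set $\mathcal E\subset\mathcal O$ of measure at most $D^{-2}$ with this property. If $\Omega\notin\mathcal E$ and the fibre $S_{\Omega,y}$ is $D^{-\log D}$-thin, then for every $k\in\mathbb R^d$ there is $L\in[D,D^{C_*}]$ such that
$$k+\omega_n\notin S_{\Omega,y}+2\pi\mathbb Z^d\qquad\text{for all }L<|n|\le L^\beta .$$

*Proof.* Put $h=D^{-\log D}$. Call a set *tame* if its complexity is at most $D^C$ with $C=C(b,d)$. Delete from $S$ all fibres that are not $h$-thin. The result is tame by (F1).

*Step 1: eliminating $y$ and $k$.* Let $r=d+3$. Let $\mathcal A_r$ be the set of $(\Omega,x_1,\dots,x_r)\in\mathcal O\times[-2D,2D]^{rd}$ for which some $y,k$ satisfy $k+x_j\in S_{\Omega,y}$ for all $j$. Its fibre over $\Omega$ lies within $h$ of
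$$\{(x_1,\dots,x_r):\ \exists y,k\ \ \forall j,\ \ k+x_j\in\partial S_{\Omega,y}\}.$$
This set is tame and has dimension at most $2+d+r(d-1)<rd$. By (F2), the fibre of $\mathcal A_r$ over each $\Omega$ has measure at most $\mu_r:=h^{1/2}$.

For $j=r,\dots,1$, set $\mu_{j-1}=\mu_j^{1/2}$ and $\eta_j=\mu_{j-1}^{1/d}$. Let $\mathcal A_{j-1}$ consist of the points $(\Omega,x_1,\dots,x_{j-1})$ over which the fibre of $\mathcal A_j$ is not $\eta_j$-thin. These sets are tame. By Fubini, the fibre of $\mathcal A_j$ over each $\Omega$ has measure at most $\mu_j$, and $\mathcal A_0=\emptyset$. Each $\eta_j$ is smaller than any fixed negative power of $D$, for large $D$.

*Step 2: one frequency vector.* Let $\eta$ be one of the $\eta_j$, and let $\mathcal B\subset\mathcal O\times[-2D,2D]^d$ be tame and $\eta$-thin. Let $1\le L\le L'$, with $L'$ at most a fixed power of $D$. We claim that
$$\operatorname{mes}\{\Omega:\ (\Omega,\omega_n+2\pi m)\in\mathcal B\text{ for some }L\le|n|\le L',\ m\in\mathbb Z^d\}\le D^{C_1}/L,\tag{2.1}$$
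with $C_1=C_1(b,d)$.

Let $\mathcal B^+$ be the closed $\eta$-neighbourhood of $\mathcal B$. It is $D^C\eta$-thin by (F2). Let $U$ be the tame set of $\Omega\in\mathcal O$ for which the fibre $\mathcal B^+_\Omega$ contains a cube of radius $L\eta$.

The map $\Omega\mapsto\omega_n+2\pi m$ sends a cube of radius $\eta$ onto a cube of radius at least $|n|\eta$. So if $U_{n,m}=\{\Omega:(\Omega,\omega_n+2\pi m)\in\mathcal B\}$ contains a cube of radius $\eta$, its centre belongs to $U$. Thus $U_{n,m}\setminus U$ is $\eta$-thin and has measure at most $D^C\eta$. Only polynomially many pairs $(n,m)$ occur, so these sets have total measure at most $1/L$.

It remains to bound $\mu=\operatorname{mes}U$, and we may assume $\mu\ge1/L$. For $\Omega\in U$, let $x(\Omega)$ be the lexicographically first centre of a cube of radius $L\eta$ in the compact set $\mathcal B_\Omega^+$. This function is tame and bounded by $3D$.

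By (F3) and Chebyshev's inequality, $x$ is differentiable with $|\nabla x|\le D^C/\mu$ on a tame subset of $U$ of measure at least $\mu/2$. By (F2), this subset contains a cube of radius $D^{-C}\mu\ge L\eta$. On that cube, $x$ is Lipschitz with a constant $\kappa$ satisfying $1\le\kappa\le D^C/\mu$. If $\Omega_0$ is its centre, then $\mathcal B^+$ contains the cube of radius $L\eta/(2\kappa)$ about $(\Omega_0,x(\Omega_0))$. Hence $L/\kappa\le D^C$, that is, $\mu\le D^C/L$. This proves (2.1).

*Step 3: conclusion.* Put $q=2\beta r(b+d)+C_1+3$, $L_j=D^{q^j}$ and $C_*=q^r$. Suppose the conclusion fails for $(\Omega,y,k)$. Then for $0\le j\le r$ there are $n_j,m_j$ with
$$L_j<|n_j|\le L_j^\beta,\qquad k+\omega_{n_j}+2\pi m_j\in S_{\Omega,y}.$$
Set $x_j=\omega_{n_j-n_0}+2\pi(m_j-m_0)$. Then $(\Omega,x_1,\dots,x_r)\in\mathcal A_r$. Since $\mathcal A_0$ is empty, for some $j\ge1$
$$(\Omega,x_1,\dots,x_j)\in\mathcal A_j,\qquad(\Omega,x_1,\dots,x_{j-1})\notin\mathcal A_{j-1}.$$

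Fix the integer vectors $n_i-n_0$ and $m_i-m_0$ for $i<j$. There are at most $L_{j-1}^{2\beta r(b+d)}$ choices. Now $x_1,\dots,x_{j-1}$ are affine functions of $\Omega$, so the last display defines a tame $\eta_j$-thin set of pairs $(\Omega,x_j)$. Also $|n_j-n_0|\ge L_j/2$. By (2.1), the exceptional frequencies have measure at most
$$\sum_{j=1}^r2D^{C_1}L_{j-1}^{2\beta r(b+d)}/L_j\le D^{-2}.\qquad\square$$

## 3. The dual operator and the initial scale

For $k\in\mathbb R^d$, define $H(k)$ on $\ell^2(\mathbb Z^b)$ by
$$H(k)_{mn}=\begin{cases}(k+\omega_m)\cdot\hat a(m-n)(k+\omega_n)&\text{in (A)},\\ \nu(k+\omega_n)\delta_{mn}+\lambda\hat V(m-n)&\text{in (S), (Z)}.\end{cases}$$
Here $\nu(k)=k\cdot k$ in (S) and $\nu(k)=\sum_i(2-2\cos k_i)$ in (Z). We take the self-adjoint operator given by the closure of the quadratic form. In (A), Parseval's identity gives
$$\langle u,H(k)u\rangle\ge\sum_n|k+\omega_n|_2^2\,|u(n)|^2.\tag{3.1}$$
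In all cases we have the covariance relation $H(k+\omega_j)_{mn}=H(k)_{m+j,n+j}$.

Let $E$ be real, with $0\le E\le1/2$ in (A). Put $w(k)=1+k\cdot k$ in (A) and $w=1$ otherwise. Define
$$T(k)_{mn}=(H(k)-E)_{mn}/w(k+\omega_m).$$
This is holomorphic for $|\operatorname{Im}k|_2<1/2$. For $|\operatorname{Im}k|_2\le1/4$,
$$|T(k)_{mn}|\le Ce^{-2|m-n|^\sigma}\ \ (m\ne n),\qquad\sum_n|\nabla_kT(k)_{mn}|\le C(1+|k|+|m|).\tag{3.2}$$

We use the following Combes–Thomas bound. If a finite matrix $B$ satisfies the off-diagonal bound in (3.2) and $\|B^{-1}\|\le2$, then
$$|(B^{-1})_{mn}|\le4e^{-\alpha|m-n|^\sigma}\tag{3.3}$$
for a fixed $\alpha\in(0,1]$. Indeed, conjugation by the weight $e^{\alpha|\cdot-n|^\sigma}$ changes $B$ by at most $1/4$ in norm when $\alpha$ is small.

The next lemma is needed only at high energy. Put $M_0=\|\hat V\|_1+2$.

**Lemma 5.** There is $C_\#=C_\#(b,d)\ge2$ such that the following holds for almost every $\Omega$, all large $\ell$, all $E\ge\ell^{C_\#}$ and all $k$. Any sequence of distinct points of
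$$\mathcal R(k)=\{n:\big||k+\omega_n|_2^2-E\big|\le M_0\}$$
whose consecutive differences (*steps*) lie in $\Lambda_\ell$ has at most $\ell^{C_\#}$ points.

*Proof.* For almost every $\Omega$ and large $\ell$,
$$|\omega_{v_1}\wedge\dots\wedge\omega_{v_s}|\ge\ell^{-C}\quad\text{for all linearly independent }v_1,\dots,v_s\in\Lambda_\ell,\ s\le d.\tag{3.4}$$
Indeed, one coordinate of this wedge is a nonzero integer polynomial in $\Omega$ of degree at most $d$. By the Remez inequality, its modulus is below $\delta$ on a subset of $\mathcal O$ of measure at most $C\delta^{1/d}$. Borel–Cantelli gives (3.4).

Call such a sequence a *chain*. Its *rank* is the dimension of the span $F$ of the vectors $\omega_v$, where $v$ runs over its steps. A chain of rank zero is a single point. Suppose chains of rank less than $s$ have at most $J$ points, where $J$ is an integer bounded by a fixed power of $\ell$. Consider a chain of rank $s$ with more than $J$ points.

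Each of its points $n$ belongs to a subchain of $J+1$ consecutive points, which must have rank $s$. For a step $v$ of that subchain, starting at $n'$, subtracting the two resonance conditions gives $|(k+\omega_{n'})\cdot\omega_v|\le C\ell^2$. Hence $|(k+\omega_n)\cdot\omega_v|\le CJ\ell^2$. These $\omega_v$ span $F$. By (3.4) and Cramer's rule, the orthogonal projection of $k+\omega_n$ on $F$ has length at most $J\ell^C$.

If $s=d$, this contradicts $E\ge\ell^{C_\#}$ for large $C_\#$. If $s<d$, then (3.4) shows that the steps span an $s$-dimensional subspace of $\mathbb R^b$, on which $|v|\le\ell^C|\omega_v|$. The chain then has diameter at most $J\ell^C$, so it has at most $(J\ell^C)^b$ points. Induction on $s$ finishes the proof. $\square$

Now fix
$$\beta=\frac{2(b+6)}\sigma,\qquad c=\min\Big\{\frac1{4\beta C_*},\frac\sigma{4C_\#}\Big\},\qquad\varepsilon_N=e^{-N^c}.$$

**Definition.** A point $k\in\mathbb R^d$ is *$(N,\varepsilon)$-good* if there is a row vector $g$ supported in $\Lambda_N$ with
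$$\|g\|_1\le e^N,\qquad\|gT(k)-\delta_0\|_1\le\varepsilon .$$
For given $(\Omega,E,\lambda)$, *property $\mathrm P(N)$* says that every cube of radius $\varepsilon_N$ contains an $(N,\varepsilon_N)$-good point.

If $k+\omega_n$ is $(N,\varepsilon)$-good, covariance gives a row $g_n$ supported in $n+\Lambda_N$ with $\|g_n\|_1\le e^N$ and $\|g_nT(k)-\delta_n\|_1\le\varepsilon$. By (3.2), for every real $k'$ and $R\ge2N$,
$$\sum_{|m-n|>R}|(g_nT(k'))(m)|\le Ce^{N-(R/2)^\sigma}.\tag{3.5}$$

**Lemma 6.** For large $N$, the point $k$ is $(N,\varepsilon_N)$-good if

- in (S), $\mathcal R(k)\cap\Lambda_N=\emptyset$;
- in (A), $|k+\omega_n|_2\ge\max(\varepsilon_N^2,\sqrt{2E})$ for all $n\in\Lambda_N$.

*Proof.* Let $\Lambda=\Lambda_N$. In (S) we have $\|T_\Lambda^{-1}\|\le1$, and we take $g=\delta_0T_\Lambda^{-1}$.

In (A), put $\rho_n=|k+\omega_n|_2$ and $B_{mn}=(H(k)-E)_{mn}/(\rho_m\rho_n)$ for $m,n\in\Lambda$. Then $B\ge1/2$ by (3.1), so (3.3) applies. Take
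$$g(n)=\rho_0^{-1}(B^{-1})_{0n}\,\rho_n^{-1}(1+\rho_n^2),$$
and note that $\rho_m/\rho_0\le1+C|m|\varepsilon_N^{-2}$ for every $m\in\mathbb Z^b$.

In both cases $gT=\delta_0$ on $\Lambda$ and $\|g\|_1\le C\varepsilon_N^{-4}\le e^N$. By (3.3), the $\ell^1$ norm of $gT$ outside $\Lambda$ is at most $N^C\varepsilon_N^{-2}e^{-\alpha N^\sigma}\le\varepsilon_N$. $\square$

**Lemma 7.** For almost every $\Omega$ and all large $N$, property $\mathrm P(N)$ holds

1. in (A), if $0\le E\le\varepsilon_N^4/2$;
2. in (S), if $E\ge N^4$;
3. in (S) and (Z), if $|\lambda|\le\varepsilon_N^5$.

*Proof.* (1) The balls of radius $\varepsilon_N^2$ about the points $-\omega_n$, $n\in\Lambda_N$, cannot cover a cube of radius $\varepsilon_N$. Apply Lemma 6.

(3) The oscillation of $\nu$ on a cube of radius $\varepsilon_N$ is at least $\varepsilon_N^2/C$. So the cube contains a point with $|\nu(k)-E|\ge\varepsilon_N^3$. Take $g=\delta_0/(\nu(k)-E)$.

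(2) Let $k_*$ be the centre of the cube. By Lemma 6 we may assume $\sqrt E/2\le|k_*|_2\le2\sqrt E$. Put $\ell=N^{1/(2C_\#)}$. Let $X$ consist of $0$ and all points reachable from $0$ by steps in $\Lambda_\ell$ that land in $\mathcal R(k_*)$. Set $\Lambda=X+\Lambda_\ell$ and $Y=\Lambda\setminus X$. Then $Y\cap\mathcal R(k_*)=\emptyset$, and $\Lambda\subset\Lambda_N$ by Lemma 5.

Consider $k=k_*+tk_*/|k_*|_2$ for $0\le t\le\varepsilon_N/(5\sqrt E)$. The matrix $\partial_tT_\Lambda$ is diagonal, with entries in $[\sqrt E/2,5\sqrt E]$. Thus $\|T_Y^{-1}\|\le1$ along the whole segment. Every ordered eigenvalue of $T_\Lambda$ increases at rate at least $\sqrt E/2$, so $\|T_\Lambda^{-1}\|\le\varepsilon_N^{-2}$ for some $t$.

For this $t$, take $g=\delta_0T_\Lambda^{-1}$. Since $g|_Y=-g|_X\,T_{XY}T_Y^{-1}$, (3.3) gives
$$|g(n)|\le N^C\varepsilon_N^{-2}e^{-\alpha\operatorname{dist}(n,X)^\sigma}.$$
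Hence $\|gT-\delta_0\|_1\le N^C\varepsilon_N^{-2}e^{-\alpha\ell^\sigma}\le\varepsilon_N$, because $\ell^\sigma\ge N^{2c}$. $\square$

## 4. Multiscale analysis

### A semi-algebraic bad set

Let $T^N$ be the part of $T$ with rows in $\Lambda_N$ and columns in $\Lambda_{N^{2/\sigma}}$. In (Z), restrict $k$ to $[-\pi,\pi]^d$ and replace the cosine by its Taylor polynomial of degree $N^2$. Each row of $T^N$ is within $e^{-2N}$ in $\ell^1$ of the corresponding row of $T$. Put
$$\Psi=\min_g\big(\|gT^N-\delta_0\|_2^2+\varepsilon_N^2e^{-2N}\|g\|_2^2\big)=\Big[\big(1+\varepsilon_N^{-2}e^{2N}(T^N)^*T^N\big)^{-1}\Big]_{00}.$$
By Cramer's rule, $\Psi$ is a rational function of $(\Omega,E,\lambda,k)$. The set $\Sigma_N=\{\Psi>5\varepsilon_N^2\}$ has complexity at most $N^{C_2}$, with $C_2=C_2(b,d,\sigma)$.

Let $\mathrm{Bad}_N\subset\mathbb R^d$ be its fibre over $(\Omega,E,\lambda)$, extended periodically in (Z). Comparing $\ell^1$ and $\ell^2$ norms gives, for large $N$,
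$$k\text{ is }(N,\varepsilon_N)\text{-good}\ \Longrightarrow\ k\notin\mathrm{Bad}_N\ \Longrightarrow\ k\text{ is }(2N,\varepsilon_N^{1/2})\text{-good}.\tag{4.1}$$
So $\mathrm P(N)$ implies that $\mathrm{Bad}_N$ is $\varepsilon_N$-thin. By (F2), it also implies that
$$\mathrm{Bad}_N\text{ fills at most a proportion }N^C\varepsilon_N/R\text{ of any cube of radius }R\le1.\tag{4.2}$$

Fix an integer $p\ge\max(4/c,C_2)$, and put $D_N=N^{2cp^2}\ge N^{8p}$. Call $N$ *admissible* if $E\le D_N$ in model (S). In the other models every $N$ is admissible. In (A) and (S), Lemma 6 shows that for large admissible $N$, every $k$ with $|k|>D_N$ is $(N,\varepsilon_N)$-good.

Apply Lemma 4 to $\Sigma_N\cap\{|k|\le D_N\}$, with $y=(E,\lambda)$ and $D=D_N$, and use Borel–Cantelli. For almost every $\Omega$ and all large admissible $N$, we obtain:

> **(M)** If $\mathrm P(N)$ holds, then for every $k$ there is $L\in[D_N,D_N^{C_*}]$ such that $k+\omega_n$ is $(2N,\varepsilon_N^{1/2})$-good whenever $L<|n|\le L^\beta$.

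From now on, fix $\Omega$ satisfying (M) and Lemma 7. These conditions do not involve $\theta$.

### The inductive step

**Lemma 8.** For large admissible $N$, properties $\mathrm P(N)$ and $\mathrm P(N^p)$ imply $\mathrm P(N^{p^2})$.

*Proof.* Write $N_1=N^p$ and $N_2=N^{p^2}$. Given $k_*$, we seek an $(N_2,\varepsilon_{N_2})$-good point within $\varepsilon_{N_2}$ of $k_*$. By Lemma 6 or periodicity, we may assume $|k_*|\le D_{N_2}$. Take $L$ from (M) at $k_*$, and put $\Lambda=\Lambda_{L^\beta}$. Our choices give
$$L\ge N_2^{2c}\ge N_1^8,\qquad L^\beta\le N_2^{1/2}.$$

Let $\varrho=e^{-3N}$. Since $\varepsilon_{N_1}\le e^{-N^4}$, (4.2) provides a real $k_0\ne k_*$ with $|k_0-k_*|_2\le\varrho/2$ and $k_0+\omega_n\notin\mathrm{Bad}_{N_1}$ for all $|n|\le L$.

For $|n|\le L$, let $g_n$ be the row given by (4.1) at scale $N_1$ and the point $k_0$. For $L<|n|\le L^\beta$, let $g_n$ be the row given by (M) at $k_*$. These rows are now fixed. Let $M(k)$ be the $\Lambda\times\Lambda$ matrix whose rows are the restrictions of $g_nT(k)$ to $\Lambda$.

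By (3.2), for complex $k$ with $|k-k_0|_2\le6\varrho$,
$$\|g_nT(k)-\delta_n\|_1\le2\varepsilon_N^{1/2}\ \ (|n|>L),\qquad\|g_nT(k)\|_1\le e^L\ \ (|n|\le L).$$
At $k_0$ the first bound holds for every $n\in\Lambda$. As $\varepsilon_N^{1/2}|\Lambda|\to0$, we get $|\det M(k_0)|\ge1/2$. By Hadamard's inequality, $\det M(k)$ and all cofactors are bounded by $e^{L^{b+2}}$ on this complex ball.

We use Cartan's estimate [Le, Lecture 11] in the following form. Suppose $f$ is holomorphic on $|\zeta|\le6\varrho$, with $|f(0)|\ge1/2$ and $|f|\le e^{A}$, where $A\ge1$. For $0<s<1/2$, we then have $|f|\ge s^{CA}$ on $|\zeta|\le\varrho$, outside discs whose radii sum to at most $s\varrho$.

Apply this to $\det M$ on the complex line through $k_0$ and $k_*$, with $s=e^{-L}$. We obtain a real $k$ with $|k-k_*|\le e^{-L}$ and $|\det M(k)|\ge e^{-CL^{b+3}}$. By Cramer's rule, $y=\delta_0M(k)^{-1}$ satisfies $\|y\|_1\le e^{L^{b+4}}$. Define
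$$g=\sum_{n\in\Lambda}y(n)g_n,\qquad z=\sum_{n\in\Lambda}y(n)\big(\delta_n-g_nT(k)\big)=y-gT(k).$$
On $\Lambda$ we have $gT(k)=\delta_0$ and $z=y-\delta_0$. Outside $\Lambda$ we have $z=-gT(k)$.

Let $m(r)=\sum_{|n|>r}|z(n)|$ and $R=L^{\beta/2}$, so that $R^\sigma=L^{b+6}$. For $r\ge L$, split the sum defining $z$ at $|n|=r$ and use (3.5) on the inner part. This gives
$$m(r+R)\le2\varepsilon_N^{1/2}m(r)+C\|y\|_1e^{2N_1-(R/2)^\sigma}\le\tfrac12m(r)+e^{-2L}.$$
Also $m(L)\le e^{L^{b+5}}$. After $\lfloor R\rfloor-1$ iterations,
$$\|gT(k)-\delta_0\|_1=m(L^\beta)\le e^{-L}\le\varepsilon_{N_2}.$$
Finally, $g$ is supported in $\Lambda_{N_2}$ and $\|g\|_1\le e^{L^{b+5}}\le e^{N_2}$. $\square$

Fix an integer $N_*$ beyond which all the preceding statements hold. Set
$$E_-=\tfrac12\varepsilon_{N_*^p}^4,\qquad E_+=N_*^{4p},\qquad\lambda_0=\varepsilon_{N_*^p}^5.$$
From now on we work in one of the cases of Theorem 1.

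**Proposition 9.** Let $K\subset I$ be compact. For all large $s$ and every $E\in K$, there is an admissible $N\in[s,s^p]$ for which $\mathrm P(N)$ holds.

*Proof.* In (S) with $E>E_+$, put $N_0=\lfloor E^{1/(4p)}\rfloor$, so that $N_0^{4p}\le E\le D_{N_0}$. In all other cases put $N_0=N_*$. Then $N_0$ is admissible, and Lemma 7 gives $\mathrm P(N_0)$ and $\mathrm P(N_0^p)$. Lemma 8 gives $\mathrm P(N_0^{p^j})$ for all $j$. Since $N_0$ is bounded on $K$, the claim follows. $\square$

**Lemma 10.** Let $N$ be large, $R\ge N^{2/\sigma}$ and $u\in\ell^\infty(\mathbb Z^b)$. Suppose that, for all $|n-n_0|\le R^2$, the point $k+\omega_n$ is $(2N,1/4)$-good and $|(T(k)u)(n)|\le e^{-3N}|u(n)|$. Then
$$|u(n_0)|\le e^{-R^\sigma/4}\|u\|_\infty.$$

*Proof.* Write $u(n)=g_nTu-(g_nT-\delta_n)u$. By (3.5), for $|n-n_0|\le R^2-R$,
$$|u(n)|\le\tfrac12\sup_{|m-n|\le R}|u(m)|+Ce^{2N-(R/2)^\sigma}\|u\|_\infty.$$
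Iterate $\lfloor R\rfloor-1$ times. $\square$

## 5. Reduction to matrices of polylogarithmic size

Fix a compact interval $K\subset I$. Constants may now depend on $K$ and on the other fixed data.

**Proposition 11.** Let $s$ be large, $r=s^{p^3}$ and $\Lambda_r\subset\Lambda\subset\Lambda_{10r}$. For every $k\in\mathbb R^d$ and every Lipschitz function $\varphi$ supported in $K$,
$$\big\|\big(\varphi(H(k))-\varphi(H_\Lambda(k))\big)\delta_0\big\|_1\le e^{-s}\operatorname{Lip}\varphi.$$

*Proof.* We first prove the bound $e^{-2s}\operatorname{Lip}\varphi$ in $\ell^2$. In (A), (3.1) implies that $\varphi(H(k))\delta_0$ and $\varphi(H_\Lambda(k))\delta_0$ have norm at most $C\|\varphi\|_\infty/|k|$. So in that model we may assume $|k|\le e^{s^p}$.

Put $\eta=e^{-3s^p}$. Let $E\in K$, $z=E\pm i\eta$ and $u=(H(k)-z)^{-1}\delta_0$, so that $\|u\|_2\le1/\eta$. Take $N$ from Proposition 9 and $L$ from (M). Then $L\ge s^{8p}$ and $L^\beta\le r$.

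For $n\ne0$ we have $|(Tu)(n)|\le\eta|u(n)|\le e^{-3N}|u(n)|$. Lemma 10, with $R=L^{\beta/2}/2$, gives
$$|u(n)|\le e^{-L^2}\qquad\text{for }L^\beta/3\le|n|\le2L^\beta/3.$$

Let $u'$ be the restriction of $u$ to $|n|\le L^\beta/2$. The vector $(H(k)-z)u'-\delta_0$ is made of terms $\pm H(k)_{mn}u(n)$ with $m,n$ on opposite sides of this cut. In each term, either the last bound applies to $u(n)$ or $|m-n|\ge L^\beta/6$. Moreover, in these terms $|H(k)_{mn}|\le C(e^{s^p}+L^\beta)^2e^{-2|m-n|^\sigma}$. Hence
$$\|(H(k)-z)u'-\delta_0\|_2\le e^{-L}.$$
The same bound holds with $H_\Lambda(k)$, by restriction. So the two resolvents, applied to $\delta_0$, differ by at most $2e^{-L}/\eta\le\eta$.

The Poisson integral
$$\frac1{2\pi i}\int\varphi(E)\Big(\frac1{x-E-i\eta}-\frac1{x-E+i\eta}\Big)dE$$
differs from $\varphi(x)$ by at most $C\eta^{1/2}\operatorname{Lip}\varphi$, uniformly in $x$. This proves the $\ell^2$ bound.

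To pass to $\ell^1$, telescope from $\Lambda$ through the boxes of radii $(s+j)^{p^3}$, $j\ge0$. By Cauchy–Schwarz, the $j$-th difference has $\ell^1$ norm at most $(s+j)^Ce^{-2(s+j)}\operatorname{Lip}\varphi$. Summing proves the proposition. $\square$

For large $\tau$, let $\mathcal F_\tau$ be the class of functions $\varphi$ that equal a constant outside $K$ and satisfy $\|\varphi\|_\infty\le1$ and $\operatorname{Lip}\varphi\le\tau^2$. For the rest of the paper, set
$$\ell=\log\tau,\qquad r=(10\ell)^{p^3},\qquad\Lambda=\Lambda_{5r}.$$

Let $\varphi\in\mathcal F_\tau$. By Proposition 11, covariance and taking adjoints, the $n$-th row of $\varphi(H(k))$ is within $\tau^{-8}$ in $\ell^1$ of a vector supported in $n+\Lambda_r$ with $\ell^2$ norm at most one. If $|n|\le4r$, it is also within $\tau^{-8}$ of the $n$-th row of $\varphi(H_\Lambda(k))$. All rows of both matrices have $\ell^1$ norm at most $\ell^C$. Therefore, for products of at most four factors with $\varphi_j\in\mathcal F_\tau$ and $k_j\in\mathbb R^d$,
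$$\Big\|\delta_0\prod_j\varphi_j(H(k_j))-\delta_0\prod_j\varphi_j(H_\Lambda(k_j))\Big\|_1\le\tau^{-2}.\tag{5.1}$$

We next return to physical space. Use the unitary Fourier transform, with $k\in\mathbb T^d$ in (Z). Let $\mathcal D$ be the dense set of $f$ such that $\hat f$ is smooth and compactly supported. For square integrable $g$ with $\hat g$ bounded, put
$$G_g(k)=\big(e^{-in\cdot\theta}\hat g(k+\omega_n)\big)_{n\in\mathbb Z^b}\in\ell^\infty.$$

**Lemma 12.** For every $\theta$, every $\varphi\in\mathcal F_\tau$ and almost every $k$,
$$G_{\varphi(H)g}(k)=\varphi(H(k))G_g(k),\qquad G_{e^{i\xi\cdot x}g}(k)=G_g(k-\xi).$$

*Proof.* The second identity is immediate. For the first, consider functions $F(\theta,x)$, and let $\hat F(n,k)$ denote the Fourier transform in both variables. The unitary map $F\mapsto(\hat F(n,k+\omega_n))_n$ carries the quadratic form of $\int^\oplus H_\theta\,d\theta$ to that of $\int^\oplus H(k)\,dk$. This is Aubry duality. Applying it to $F(\theta,x)=g(x)$ and using covariance gives, for almost every $\theta$,
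$$\widehat{\varphi(H_\theta)g}(k)=\sum_n\varphi(H(k))_{0n}\,e^{-in\cdot\theta}\hat g(k+\omega_n).$$

Pair both sides with $\hat f$, where $f\in\mathcal D$. The left side is continuous in $\theta$, because $H_\theta$ is norm-resolvent continuous. The right side is continuous by the uniform $\ell^1$ bound on the rows and dominated convergence. Thus the formula holds for every $\theta$. Covariance gives the other components. $\square$

## 6. The asymptotic velocity

Fix a real $\phi\in C_c^\infty(I)$, and choose $K$ to contain its support. For $\xi\in\mathbb R^d$ define the unitary operators
$$U_t=e^{-it\phi(H)},\qquad W_t(\xi)=U_{-t}\,e^{i\xi\cdot x/t}\,U_t.$$
Note that $e^{-it\phi}\in\mathcal F_\tau$ for $|t|\le2\tau$ and large $\tau$. Below, $f,g\in\mathcal D$ are fixed and $k$ ranges over a fixed bounded set. Integrals against $\hat f$ or $\hat g$ are taken over a cube $B$ containing their supports, with $B=[-\pi,\pi]^d$ in (Z).

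Put $\mathsf H(k)=H_\Lambda(k)$. In (Z), replace the cosine by its Taylor polynomial of degree $\lceil r^2\rceil$. This is a diagonal change of Hilbert–Schmidt norm at most $e^{-r}$. Since $\|\varphi(X)-\varphi(Y)\|_{HS}\le\operatorname{Lip}\varphi\,\|X-Y\|_{HS}$ for Hermitian matrices, (5.1) remains true up to a factor of 2. In all models, $\mathsf H(k)$ is now a Hermitian matrix polynomial of size and degree at most $\ell^C$.

Let $E_1(k)\le\dots\le E_{|\Lambda|}(k)$ be its eigenvalues. They are Lipschitz with constant $\ell^C$. Let $\Pi_j(k)$ be the eigenprojection for $E_j(k)$ divided by its rank $m$, so that $\varphi(\mathsf H)=\sum_j\varphi(E_j)\Pi_j$.

The functions $E_j$, $\nabla E_j$ and the entries of $\Pi_j$ have complexity at most $\ell^C$. Indeed, $P(k,E)=\det(E-\mathsf H(k))$ has only real roots in $E$. By Descartes' rule, the condition $E=E_j(k)$ and the multiplicity $m$ are determined by the signs of $P$ and its $E$-derivatives. Moreover,
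$$\Pi_j(k)=\frac{\partial_E^{m-1}\operatorname{adj}(E-\mathsf H(k))}{\partial_E^mP(k,E)}\bigg|_{E=E_j(k)}.$$
Now apply (F1), one entry at a time.

Set $v_j=\phi'(E_j)\nabla E_j$, with value zero where $E_j$ is not differentiable. By (F3), for any fixed cube $B'$ and $|y|\le1$,
$$\sum_j\int_{B'}\Big(\|\Pi_j(k+y)-\Pi_j(k)\|+|v_j(k+y)-v_j(k)|\Big)dk\le\ell^C|y|.\tag{6.1}$$

**Proposition 13.** The strong limit $W(\xi)=\lim_{t\to+\infty}W_t(\xi)$ exists. It equals $e^{i\xi\cdot Q}$ for commuting self-adjoint operators $Q_1,\dots,Q_d$ that commute with $H$. Put $\Delta=(1+|\xi|)^2\ell^C/\tau$. Uniformly in $\xi$ and $\varphi\in\mathcal F_\tau$,
$$\langle f,\varphi(H)(W(\xi)-W_\tau(\xi))g\rangle=O(\Delta),\tag{6.2}$$
$$\langle f,\varphi(H)W(\xi)g\rangle=\sum_j\int_B\overline{\hat f}\,\varphi(E_j)\,e^{i\xi\cdot v_j}\,(\Pi_jG_g)(0)\,dk+O(\Delta).\tag{6.3}$$

*Proof.* The estimates are trivial for $|\xi|>\tau$, so assume $|\xi|\le\tau$. For $t\in[\tau,2\tau]$ put
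$$\mathsf W_t(k)=e^{it\phi(\mathsf H(k))}e^{-it\phi(\mathsf H(k-\xi/t))},\qquad\mathsf W(k)=\sum_je^{i\xi\cdot v_j(k)}\Pi_j(k).$$
Expand the second factor of $\mathsf W_t$ in the $\Pi_j(k-\xi/t)$, and replace these by $\Pi_j(k)$. The phase that then multiplies $\Pi_j(k)$ is, for almost every $k$,
$$t\big[\phi(E_j(k))-\phi(E_j(k-\xi/t))\big]=\int_0^1\xi\cdot v_j(k-s\xi/t)\,ds.$$
Applying (6.1) to the replacement and to this phase gives
$$\int_{B'}\|\mathsf W_t(k)-\mathsf W(k)\|\,dk=O(\Delta).\tag{6.4}$$

By Lemma 12 and (5.1),
$$\langle f,\varphi(H)W_t(\xi)g\rangle=\int_B\overline{\hat f(k)}\,\big(\varphi(\mathsf H(k))\mathsf W_t(k)G_g(k-\xi/t)\big)(0)\,dk+O(\tau^{-2}).$$
As a map into $\ell^2(\Lambda)$, $G_g$ is bounded and Lipschitz with constants $\ell^C$. So (6.4) proves (6.3) with $W_t$ in place of $W$. The main term does not depend on $t$. Hence, for $t,t'\in[\tau,2\tau]$,
$$\langle f,\varphi(H)(W_t(\xi)-W_{t'}(\xi))g\rangle=O(\Delta).\tag{6.5}$$

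Similarly, with $k'=k+\xi/t$,
$$\langle g,W_t(\xi)^*W_{t'}(\xi)g\rangle=\int_B\overline{\hat g(k)}\,\big(\mathsf W_t(k')^*\mathsf W_{t'}(k')G_g(k'-\xi/t')\big)(0)\,dk+O(\tau^{-2}).$$
By (6.4) and the unitarity of $\mathsf W_t$, this equals $\|g\|^2+O(\Delta)$. Therefore $\|(W_t(\xi)-W_{t'}(\xi))g\|^2=O(\Delta)$.

Summing over dyadic time intervals proves strong convergence on $\mathcal D$, and hence everywhere. Since the classes $\mathcal F_\tau$ increase with $\tau$, summing (6.5) in the same way proves (6.2). Then (6.3) follows.

The relation $W_t(\xi)W_t(\xi')=W_t(\xi+\xi')$ passes to the limit, so $W$ is a unitary group. It is weakly measurable, being a pointwise limit of continuous groups. The theorems of von Neumann and Stone [RS, §VIII.4] give $W(\xi)=e^{i\xi\cdot Q}$.

Finally, $e^{-iy\cdot x}He^{iy\cdot x}\to H$ in the norm-resolvent sense as $y\to0$. So $\|[W_t(\xi),(H-i)^{-1}]\|\to0$, and $W(\xi)$ commutes with $H$. $\square$

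Let $P_0$ be the orthogonal projection onto $\bigcap_i\ker Q_i$.

**Proposition 14.** Let $\chi$ be Lipschitz, with $0\le\chi\le1$ and compact support in $\{\phi'\ne0\}$. Then $\chi(H)P_0=0$.

*Proof.* Take $f=g$ and $\varphi=\chi$ in (6.3). Integrate in $\xi$ against the Gaussian probability measure with characteristic function $e^{-\sqrt\tau|v|_2^2}$. Its second moment is $O(\sqrt\tau)$. Since $P_0\le e^{-\sqrt\tau|Q|_2^2}$ and all these operators commute with $\chi(H)$,
$$0\le\langle g,\chi(H)P_0g\rangle\le C\sum_j\int_B\chi(E_j)\,e^{-\sqrt\tau|v_j|_2^2}\,|(\Pi_jG_g)(0)|\,dk+\ell^C\tau^{-1/2}.$$
We have $|(\Pi_jG_g)(0)|\le\ell^C(\Pi_j)_{00}^{1/2}$, and $|\phi'|$ is bounded below on $\operatorname{supp}\chi$. Hence
$$\langle g,\chi(H)P_0g\rangle\le\ell^C\Big(\tau^{-1/2}+\sum_j\operatorname{mes}X_j\Big),\tag{6.6}$$
where $X_j$ is the set of $k\in B$ at which $E_j$ is differentiable and
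$$E_j(k)\in K,\qquad|\nabla E_j(k)|\le\tau^{-1/8},\qquad\Pi_j(k)_{00}\ge\tau^{-1}.$$

We claim that $X_j$ is $h$-thin for $h=\ell^{-\log\ell}$. Suppose it contains a cube of radius $h$, and let $E\in K$ be the value of $E_j$ at the centre. Then $|E_j-E|\le\tau^{-1/8}$ on the cube.

Proposition 9 gives $N\in[\ell^{1/(2p)},\ell^{1/2}]$ such that $\mathrm P(N)$ holds at the energy $E$. Since $|\Lambda|N^C\varepsilon_N/h\to0$, (4.2) gives a point $k$ of the cube with $k+\omega_n\notin\mathrm{Bad}_N$ for all $n\in\Lambda$.

At this $k$, the matrix $\mathsf H(k)$ has a unit eigenvector $\psi$ with eigenvalue $E_j(k)$ and $|\psi(0)|\ge\tau^{-1/2}=e^{-\ell/2}$. Extend $\psi$ by zero. On $\Lambda$,
$$|(T(k)\psi)(n)|\le(\tau^{-1/8}+e^{-r})|\psi(n)|\le e^{-3N}|\psi(n)|.$$
Apply Lemma 10 with $n_0=0$ and $R=r^{1/2}$. Since $p\ge4/\sigma$, we have $R^\sigma\ge\ell^2$, and so $|\psi(0)|\le e^{-\ell^2/4}$. This contradiction proves the claim.

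The set $X_j$ has complexity at most $\ell^C$, so (F2) gives $\operatorname{mes}X_j\le\ell^Ch$. Letting $\tau\to\infty$ in (6.6) proves the proposition. $\square$

## 7. Proofs of the main results

**Proof of Theorem 1.** Keep the notation of Section 6. Since $U_tW_t(\xi)=e^{i\xi\cdot x/t}U_t$, for $f,g\in\mathcal D$ we have
$$\langle f,U_t(W(\xi)-1)g\rangle=\langle f,U_t(W(\xi)-W_t(\xi))g\rangle+\langle(e^{-i\xi\cdot x/t}-1)f,U_tg\rangle.$$
As $t\to+\infty$, the first term is $O((\log t)^C/t)$ by (6.2). The second is $O(1/t)$, because $|x|f$ is square integrable. Taking adjoints, exchanging $f$ and $g$, and replacing $\xi$ by $-\xi$ gives the same decay as $t\to-\infty$.

Thus the complex measure $Z\mapsto\langle f,1_Z(\phi(H))(W(\xi)-1)g\rangle$ has a square integrable Fourier transform, so it is absolutely continuous. By density, $1_Z(\phi(H))(W(\xi)-1)=0$ for every Borel null set $Z$.

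The Lipschitz function $\phi$ maps null sets to null sets. So also $1_Z(H)(W(\xi)-1)=0$ for every Borel null set $Z$ and every $\xi$. These operators commute, hence $1_Z(H)=P_0\,1_Z(H)$. Proposition 14 now gives $\chi(H)1_Z(H)=0$.

For any compact interval in $I$, we can choose $\phi$ and $\chi$ with $\chi=1$ on that interval. Therefore $1_{Z\cap I}(H)=0$ for every Borel null set $Z$. $\square$

**Proof of Theorem 2.** Let $J\subset I$ be a compact interval, and choose $\phi\in C_c^\infty(I)$ equal to $\Phi$ near $J$. The group $W(\xi)$ preserves $\mathcal H_J=\operatorname{Ran}1_J(H)$. For $f\in\mathcal H_J$, Proposition 13 says that
$$\big\|e^{i\xi\cdot x/t}e^{-it\Phi(H)}f-e^{-it\Phi(H)}W(\xi)f\big\|\to0.$$
This determines $W(\xi)f$ independently of $\phi$. The groups obtained for different $J$ therefore define one strongly continuous unitary group $e^{i\xi\cdot Q}$ on $\mathcal H_I$. It commutes with $H$, and it has no nonzero fixed vector by Proposition 14.

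By density, (1.1) holds for $F(v)=e^{i\xi\cdot v}$ and all $f\in\mathcal H_I$. Fourier inversion and dominated convergence extend it to Schwartz functions $F$. Uniform approximation extends it to $F\in C_0(\mathbb R^d)$.

For bounded continuous $F$, write $F=F\zeta+F(1-\zeta)$ with a continuous compactly supported cutoff $\zeta$. The second part contributes at most $2\|F\|_\infty\|(1-\zeta)(Q)f\|$ to the upper limit in (1.1). This tends to zero as $\zeta\uparrow1$. $\square$

**Proof of Corollary 3.** Put $f=1_I(H)u_0$, $u(t)=\cos(t\sqrt H)u_0$ and $F(v)=\min(|v|,1)$. Theorem 2 with $\Phi(E)=\sqrt E$ gives
$$\langle u(t),F(x/t)e^{-it\sqrt H}f\rangle=\tfrac12\langle f,(1+e^{-2it\sqrt H})F(Q)f\rangle+o(1).$$
By Theorem 1 and the Riemann–Lebesgue lemma, this tends to $\frac12\langle f,F(Q)f\rangle$. That number is positive, because $Q$ has no nonzero joint null vector. The modulus of the left side is at most $t^{-1}\||x|u(t)\|\,\|f\|$, and the corollary follows. $\square$
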